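\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\A}{\mathcal A}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[One-dimensional symmetry up to dimension eight]{One-dimensional symmetry for nonlocal semilinear equations with compactly supported kernels, up to dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded entire solutions of $\LL u=f(u)$, where $f$ is a bistable nonlinearity such as $u-u^3$ and $\LL$ has a radial, compactly supported kernel, either bounded or with a fractional singularity. We prove that stable solutions are one-dimensional for $n\le7$ and that monotone solutions are one-dimensional for $n\le8$. We assume no energy bound, no limits at infinity and no smallness of the range of interaction. The main tool is a Simons-type inequality for the sum of the curvatures of the two balls inscribed on either side of the interface.
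\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{EQ}
\LL u=f(u)\ \text{ in }\R^n,\qquad \LL u(x):={\rm P.V.}\int_{\R^n}\big(u(x)-u(y)\big)K(x-y)\,dy,
\end{equation}
with a compactly supported kernel $K\ge0$. It models phase separation and dispersal when interactions have finite range \cite{AB,BFRW}. As in Hamel, Ros-Oton, Sire and Valdinoci \cite{HRSV}, we assume either
\begin{equation}\label{K1}
m_0\chi_{B_{r_0}}(z)\le K(z)\le M_0\chi_{B_{R_0}}(z)
\end{equation}
or, for some $s\in(0,1)$,
\begin{equation}\label{K2}
m_0\chi_{B_{r_0}}(z)\le |z|^{n+2s}K(z)\le M_0\chi_{B_{R_0}}(z),
\end{equation}
with positive constants $m_0,M_0,r_0,R_0$. The question we address is the analogue for \eqref{EQ} of a conjecture of De Giorgi.

\begin{conj}
A bounded solution of $-\Delta u=u-u^3$ in $\R^n$ with $\partial_{x_n}u>0$ depends on one Euclidean variable, at least if $n\le8$.
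\end{conj}

This was proved for $n=2,3$ in \cite{GG,AC}, and for $n\le8$ in \cite{S} under the assumption $u\to\pm1$ as $x_n\to\pm\infty$. It fails for $n\ge9$ \cite{DKW}. Removing the limit assumption amounts to classifying stable solutions in one dimension less. This has been done very recently: in $\R^3$ \cite{CFFFS,L1}, in $\R^4$ and then up to $\R^7$ under an energy bound \cite{FSS,L2}, and in $\R^7$ without it \cite{OAI}. For the fractional Laplacian we refer to \cite{CSM,SV,CC,DSV,S2,FiS}.

Compactly supported kernels have no scaling and no extension problem, and the gradient bound of Modica is not available. Symmetry in the plane was proved in \cite{HRSV}, where the higher dimensional case was posed as an open problem. The extensions in \cite{FS,FG} are also two-dimensional, and we know of no published result for $n\ge3$. We solve the problem for radial kernels in the whole range of the conjecture, under the following assumptions.
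\begin{itemize}
\item[(K)] $K$ is radial and satisfies \eqref{K1} or \eqref{K2}. In case \eqref{K1}, it has bounded variation.
\item[(W)] $f=-W'$, where $W$ is smooth and even, $W(\pm1)=0$, $W'<0$ in $(0,1)$, and $W''(0)<0<W''(1)$. In case \eqref{K1}, $\int K+W''>0$ on $[-1,1]$.
\end{itemize}
Under these assumptions, solutions with values in $[-1,1]$ are smooth. There is an increasing solution $g$ of one variable with $g(\pm\infty)=\pm1$ and $g(0)=0$; see Section~\ref{PRE}. A \emph{layer} is a function $g(e\cdot x-c)$ with $|e|=1$.

\begin{thm}\label{MONO}
Assume {\rm(K)}, {\rm(W)} and $3\le n\le8$. If $u:\R^n\to[-1,1]$ solves \eqref{EQ} and $\partial_{x_n}u>0$, then $u$ is a layer.
\end{thm}

A solution is \emph{stable} if, for all $\xi\in C^\infty_c(\R^n)$,
\[
Q(\xi):=\frac12\iint\big(\xi(x)-\xi(y)\big)^2K(x-y)\,dx\,dy+\int W''(u)\xi^2\ge0 .
\]
Monotone solutions are stable \cite[Section 3]{HRSV}. Theorem~\ref{MONO} will be deduced from the next result.

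\begin{thm}\label{STAB}
Assume {\rm(K)}, {\rm(W)} and $3\le n\le7$. Every stable solution $u:\R^n\to[-1,1]$ of \eqref{EQ} is a layer or one of the constants $\pm1$.
\end{thm}

\begin{rema}\rm
The last condition in (W) is the usual one for the smoothness of fronts \cite{BFRW}. For $f(u)=u-u^3$ it reads $\int K>1$. It holds automatically on the range of a $C^1$ strictly monotone solution, because $(\int K+W''(u))\,\partial_nu=K*\partial_nu>0$.

For the Laplacian the dimensions $7$ and $8$ are optimal \cite{PW,DKW}. We expect the same here but do not prove it. We do not treat non-radial kernels.
\end{rema}

We do not use the classification for the Laplacian. We do use the stable Bernstein theorem in the following form, due to Hong, Li and Wang \cite{HLW}; lower dimensions follow from $n=7$ by taking products.
\begin{itemize}
\item[(B)] A complete, connected, two-sided, stable minimal immersed hypersurface of $\R^n$, $n\le7$, is a hyperplane.
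\end{itemize}

The proof shows that the \emph{bad set}, where $u$ is far from a layer, is empty; this point of view comes from \cite{FSS,CFFFS}. Away from the bad set, the interface consists of sheets that obey a Toda system, as in the work of Wang and Wei \cite{WW}. Let $\mathsf B$ be the size of the bad set. We compare two estimates for cutoff functions that equal one wherever the interface fails to be a single regular sheet at scale $L$.
\begin{itemize}
\item Every such cutoff has Dirichlet energy at least $cL^{4.6}\,\mathsf B$.
\item If $n\le7$, the Toda system provides one with energy at most $CL^{4.51}\,\mathsf B$.
\end{itemize}

The first estimate rests on the two-point method of Andrews \cite{An} and Brendle \cite{Br} for inscribed balls. The reach of the interface also plays a central role in \cite{OAI}. Here we \emph{add} the curvatures $k_\pm$ of the balls inscribed on the two sides. On an embedded minimal hypersurface, $w=1/(k_++k_-)$ then satisfies $\Delta w\le|A|^2w$. This allows the test functions $w^{-q}$, in the spirit of \cite{SSY}, for all $q<1+\sqrt2$, and it requires no area bound.

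Section~\ref{PRE} collects preliminary facts. Section~\ref{SH} derives the equation and the stability inequality of the sheets, and Section~\ref{ONE} treats a single sheet. Section~\ref{BALL} proves the first estimate. Section~\ref{PF} proves the second and completes the proof of Theorem~\ref{STAB}. Monotone solutions are discussed in Section~\ref{EXT}.

\section{Preliminary results}\label{PRE}

Throughout, $u$ is a stable solution, $n\le8$, $N=n-1$, and $x=(x',t)\in\R^N\times\R$. We write $X\lesssim Y$ for $X\le CY$.

Let $b$ have bounded derivatives of all orders, with $\int K+b\ge c>0$ in case \eqref{K1}. Then
\begin{equation}\label{REG}
\|v\|_{C^k(B_1)}\lesssim\|v\|_{L^2(B_C)}+\|(\LL+b)v\|_{C^k(B_C)} .
\end{equation}
In case \eqref{K1} this holds because convolution with $K$ gains a derivative. In case \eqref{K2} one applies the local boundedness and H\"older estimates of \cite{DKP} to difference quotients. In the same way, all derivatives of $u$ are bounded. Hence stable solutions form a compact family in $C^\infty_{loc}$. By interpolation, a function of size $E$ with bounded derivatives of all orders has $C^k$ norm $O(E^{1-\e})$ for every $\e>0$.

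Fix $\kappa\in(0,1)$ with $W''>0$ on $[1-\kappa,1]$, and set $\T=\{|u|\le1-\kappa\}$ and $\Sig\!\!=\Sigma=\{u=0\}$. The maximum principle and \eqref{REG} give
\begin{equation}\label{DEC}
1-|u|+|\nabla u|\lesssim e^{-c\,\dist(x,\T)}.
\end{equation}
In particular $u\equiv\pm1$ if $\T=\emptyset$, and we exclude this case.

Let $K_1(s)=\int K(z',s)\,dz'$ and $\Lambda(z)=\int K_1(s)(\cosh zs-1)\,ds$, so that $\LL e^{zt}=-\Lambda(z)e^{zt}$. Define $\lambda>0$ by $\Lambda(\lambda)=W''(1)$. If $b=W''(1)+O(e^{-ct})$ with $0<c<\lambda$, then for large $C$ and large $t$ the functions
\begin{equation}\label{BAR}
e^{-\lambda t}\mp Ce^{-(\lambda+c)t},\qquad e^{\lambda t}\pm Ce^{(\lambda-c)t}
\end{equation}
are supersolutions (upper sign) and subsolutions (lower sign) of $\LL+b$.

The profile $g$ exists by \cite{AB,CP}. It is unique by sliding, hence odd, and $g'>0$ by the strong maximum principle. We put $\LL_0=\LL+W''(g(t))$.

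\begin{lem}\label{LAY}
There is $\alpha>0$ such that $1-g\sim\alpha e^{-\lambda t}$ and $g'\sim\lambda\alpha e^{-\lambda t}$ as $t\to+\infty$. Every bounded solution of $\LL_0J=0$ in $\R^n$ is a multiple of $g'$.
\end{lem}

\begin{proof}
By \eqref{BAR}, $p=e^{\lambda t}(1-g)$ stays between two positive constants. Its values on $[t,\infty)$ lie, up to $o(1)$, between its extrema on $[t-R_0,t]$. Translates of $p$ along a sequence realizing $\limsup p$ converge to a solution of $\int(p(t)-p(t+s))e^{-\lambda s}K_1(s)\,ds=0$ with an interior maximum, hence to a constant. So $p$ converges, and \eqref{REG} gives the behavior of $g'$.

By the maximum principle for large $|t|$, we have $|J|\lesssim g'$. For horizontal $y$, the supremum $m$ of $(J(\cdot+y)-J)/g'$, if positive, is approached at bounded $t$. Along horizontal translates this quotient then tends to the constant $m$, by the strong maximum principle. Summing over multiples of $y$ contradicts the boundedness of $J$. So $J=J(t)$, and the strong maximum principle shows that $J/g'$ is constant.
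\end{proof}

The surface tension and the interaction constant are
\[
\sigma=\frac12\int_\R\int_{\R^n}g'(t)g'(t+z_n)z_1^2K(z)\,dz\,dt,\qquad a=\alpha^2\lambda\Lambda'(\lambda).
\]
The next lemma uses the sliding method of \cite{BHM}.

\begin{lem}\label{SLI}
Suppose that, for some unit vector $e$, we have $\pm u(x+y)>1-\kappa$ whenever $x\in\T$ and $\pm y\cdot e\ge C(1+|y|)^{3/4}$. Then $u$ is a layer.
\end{lem}

\begin{proof}
Let $v$ be a unit vector with $v\cdot e>0$, and let $u_s=u(\cdot+sv)$. Suppose that, wherever $u>u_s$, the two values both exceed $1-\kappa$ or are both below $\kappa-1$. Then $u\le u_s$: otherwise we translate to a positive maximum of $u-u_s$ and use $W''>0$. By hypothesis this applies for all large $s$.

Let $s_*\ge0$ be least such that $u\le u_s$ for all $s\ge s_*$, and suppose $s_*>0$. If $u_{s_*}-u$ has a positive lower bound within distance $s_*+1$ of $\T$, the same argument applies to slightly smaller $s$, which is impossible. Otherwise, a limit of translates of $u$ about points of $\T$ touches its own translate by $s_*v$. It is then periodic, contrary to the hypothesis. Hence $\partial_vu\ge0$ for all such $v$, and $u$ is a layer.
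\end{proof}

Testing $(\LL+W''(u))\nabla u=0$ with $\varphi^2\nabla u$ gives the nonlocal form of the identity of Sternberg and Zumbrun \cite{SZ}. With $p=\nabla u$,
\begin{multline}\label{SZ}
Q(|p|\varphi)=\frac12\iint\Big[|p(x)||p(y)|\big(\varphi(x)-\varphi(y)\big)^2\\
-\big(|p(x)||p(y)|-p(x)\cdot p(y)\big)\big(\varphi(x)^2+\varphi(y)^2\big)\Big]K(x-y)\,dx\,dy .
\end{multline}
Set $\gamma(x)=\int(|p(x)||p(y)|-p(x)\cdot p(y))K(x-y)\,dy\ge0$. By stability,
\begin{equation}\label{GAM}
\int_{B_R}\gamma\lesssim R^{-2}\int_{B_{2R}}|\nabla u|^2\qquad\text{for large }R .
\end{equation}
For a small $\delta>0$, the \emph{bad set} is $\B=\{x:\int_{B_{1/\delta}(x)}\gamma\ge\delta\}$. By \eqref{DEC} it lies within bounded distance of $\T$.

\begin{lem}\label{GOOD}
As $\delta\to0$, the translates $u(x+\cdot)$ with $x\in\T\setminus\B$ approach the set of layers in $C^\infty_{loc}$, uniformly in $u$ and $x$. For small $\delta$, the set $\Sigma\setminus\B$ is a smooth hypersurface, and its second fundamental form satisfies $|A(x)|^2\lesssim\int_{B_C(x)}\gamma$.
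\end{lem}

\begin{proof}
A limit is stable and has $\gamma\equiv0$. It is not constant, since $0$ is unstable. Let $U\neq\emptyset$ be the set where $\nabla u$ is a positive multiple of a given vector $e$. As $\gamma=0$, the set $U$ is open, and $\partial_eu(y)K(x-y)\ge0$ for $x\in\overline U$ and a.e.\ $y$. At a point of $\partial U$ this contradicts the equation for $\partial_eu$. So $U=\R^n$, and the limit is monotone and one-dimensional. Its limits at infinity are stable constants, so it is a layer.

On $B_C(x)$ we now have $|\nabla u|\ge c$. By the Poincar\'e inequality, $\nabla u/|\nabla u|$ is within $O((\int\gamma)^{1/2})$ of a constant vector in $L^2$. Apply \eqref{REG} to the derivatives of $u$ orthogonal to that vector.
\end{proof}

We orient $\Sigma$ by $\nu=\nabla u/|\nabla u|$, and put $D\nu=-A$ and $H=\operatorname{tr}A$.

\section{The equation of the sheets}\label{SH}

Let $\rho(x)$ be the largest $R$ such that $B_R(x)\cap\B=\emptyset$ and $|A|\le1/R$ on $\Sigma\cap B_R(x)$. This function is $1$-Lipschitz. If it is infinite, we replace it by an arbitrarily large constant. In this section, $o(1)$ refers to the limit $\delta\to0$, $\rho\to\infty$, and constants do not depend on $\delta$.

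Near $x\in\Sigma$, at scale $\rho$, the interface is a union of disjoint graphs with alternating orientations, which we call \emph{sheets}. Let $D_\pm(x)$ be the distance to the next sheet on the side $\pm\nu$, truncated at $\rho/100$. Let $\pi_\pm(x)$ be the nearest point on that sheet, with $\pi_\pm(x)=x$ in the truncated case. By Lemma~\ref{GOOD}, $D_\pm\to\infty$. Disjoint sheets at distance $D$ make an angle $O(\sqrt{D/\rho})$. Therefore, when $D=D_\pm$ is not truncated,
\[
|\nabla D|\lesssim\sqrt{D/\rho},\qquad D-CD^2/\rho\le D\circ\pi_\pm\le D .
\]
Set $V_\pm=e^{-\lambda D_\pm}$ and $V=V_++V_-+\rho^{-30}$. Let $\A^2(x)$ be the mean of $|A|^2$ over the sheet through $x$ in $B_{\rho^{1/100}}(x)$. The Poincar\'e inequality and $|A|\le1/\rho$ give
\begin{equation}\label{AVG}
\int_\Sigma\A^2\varphi^2\lesssim\int_\Sigma|A|^2\varphi^2+\int_\Sigma\rho^{-1}|\nabla\varphi|^2 .
\end{equation}

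\begin{lem}\label{TAIL}
Let $d_1,d_2$ be the distances to the sheet through $x$ and to the next sheet on one side, with $d_2=\infty$ if there is none. Between these sheets, in $B_{\sqrt\rho/2}(x)$, we have $1-|u|\lesssim e^{-\lambda d_1}+e^{-\lambda d_2}+e^{-c\sqrt\rho}$. If in addition $d_1,d_2\to\infty$, then
\[
1-|u|=(\alpha+o(1))\big(e^{-\lambda d_1}+e^{-\lambda d_2}\big)+O(e^{-c\sqrt\rho}).
\]
\end{lem}

\begin{proof}
The function $v=1-|u|$ solves $(\LL+b)v=0$ with $b=W''(1)+O(e^{-c\min d_i})$. In the first pair of functions in \eqref{BAR}, replace $t$ by $d_i$ and the leading exponent $\lambda$ by $\lambda\mp C/\rho$, and sum over $i$. Since $|D^2d_i|\lesssim1/\rho$, this gives barriers in $\{\min d_i\ge T\}$ for a large constant $T$. Where $T-R_0\le d_i\le T$, Lemmas~\ref{LAY} and~\ref{GOOD} show that $ve^{\lambda d_i}$ is as close to $\alpha$ as we wish. Compare in $B_{\sqrt\rho}(x)$. The data on the lateral boundary contribute $O(e^{-c\sqrt\rho})$, because $b\ge c$.
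\end{proof}

In the next lemma $\ell,T\to\infty$ and $V=e^{-2\lambda T}$, with $V\ge\ell^{-p}$ for a fixed $p$. The integer $k$ is large and fixed.

\begin{lem}\label{LIN}
Let $\psi$ and $b$ have bounded derivatives of all orders, and let $(\LL+b)\psi=0$ in $\{|x'|<\ell,\ |t|<T\}$. Assume that $b$ is an average of values of $W''$ on $[-1,1]$, that $b=W''(g)+o(1)$, and that $|b-W''(1)|\lesssim e^{-c|t|}$. Assume also that
\[
\psi=-\alpha\big(v_\pm+o(V)\big)e^{\lambda|t|}\quad\text{for }T\le\pm t\le T+R_0,
\]
with constants $|v_\pm|\le V$. Put
\[
\phi=-\psi(\cdot,0)/g'(0),\qquad\theta=\psi+g'\phi,\qquad \mathsf q=\sup|\phi|\cdot\|(b-W''(g))g'\|_{C^k},
\]
and suppose $\sup|\phi|=o(1)$. Then, for $|x'|\le\ell/2$,
\[
|\theta|\lesssim(V+\mathsf q)e^{\lambda|t|},\qquad|\Delta\phi|\lesssim V+\mathsf q .
\]
Moreover, if $E\ge V$ and $\mathsf q=o(E)$, then $\sigma\Delta\phi(0)=-a(v_++v_-)+o(E)$.
\end{lem}

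\begin{proof}
Since $K$ is radial, the mean value formula gives $\LL_0(g'\phi)=-J_t*\Delta\phi$. Here $J_t\ge0$ is supported in $\{|x'|\le R_0\}$ and has mass $\frac12\int g'(t+z_n)z_1^2K\,dz$. Thus
\[
(\LL+b)\theta=-J_t*\Delta\phi+(b-W''(g))g'\phi,\qquad\theta(\cdot,0)=0 .
\]

\emph{Compactness.} Fix a large constant $T_1$, and let $\Theta(x')=|\Delta\phi|+\sup_{|t|\le T_1}|\theta|$. Suppose that $\Theta+\mathsf q+V\lesssim E$ on a horizontal ball of radius $d$, with $e^{-cd}\lesssim E$. On the ball of half the radius, the barriers \eqref{BAR} give
\begin{equation}\label{GRO}
\theta=-\alpha(v_\pm+o(V))e^{\lambda|t|}+O\big(Ve^{(\lambda-c)|t|}+E\big)\qquad(\pm t\ge0).
\end{equation}
On any ball of fixed radius choose a harmonic $P(x')$ with $|\phi-P|\lesssim E$. Then $\psi+g'P=\theta+g'(P-\phi)$ is $O(E)$ for bounded $t$, and its image under $\LL+b$ is $(b-W''(g))g'P$. By \eqref{REG} it is $O(E)$ in $C^k$. Its trace on $t=0$ is $g'(0)(P-\phi)$. Hence $(\theta,\Delta\phi)/E$ is locally bounded in $C^{k-2}$. If $\mathsf q=o(E)$ and $d\to\infty$, a limit $(\theta,h)$ solves
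\begin{equation}\label{LIM}
\LL_0\theta=-J_t*h\ \text{ in }\R^n,\qquad\theta(\cdot,0)=0,\qquad h\text{ bounded}.
\end{equation}

\emph{Bounded solutions of \eqref{LIM} vanish.} Indeed, $\Delta_{x'}\theta-g'h$ is a bounded solution of $\LL_0J=0$, hence a multiple of $g'$. Setting $t=0$ shows that $h$ is constant and that $\Delta_{x'}\theta=0$. So $\theta=\theta(t)$. Multiplying the equation by $g'$ gives $\sigma h=0$, and then $\theta=0$ by Lemma~\ref{LAY}.

\emph{Conclusion.} Let $y'$ maximize $\Theta(x')(1-|x'|/\ell)^p$. If the maximum were much larger than $V+\mathsf q$, then $\ell-|y'|\to\infty$. Taking $E=\Theta(y')$ would produce a nonzero bounded solution of \eqref{LIM}. This and \eqref{GRO} prove the first assertion.

For the second, normalize by $E$ at the origin. By \eqref{GRO}, the horizontal differences of the limit are $O(e^{(\lambda-c)|t|})$. They are therefore bounded, by the maximum principle, and so they vanish. Thus $h$ is constant and $\theta=\theta(t)$. Multiply \eqref{LIM} by $g'$, integrate over $(-S,S)$, and let $S\to\infty$. The left side reduces to boundary terms. The one at $+\infty$ is
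\[
\int_{t<S}\int_{t'>S}K_1(t-t')\big(\theta(t)g'(t')-g'(t)\theta(t')\big)\,dt'\,dt\ \longrightarrow\ \alpha^2\lambda\Lambda'(\lambda)\lim\frac{v_+}E ,
\]
and the other is symmetric. The right side tends to $-\sigma h$.
\end{proof}

\begin{prop}\label{MC}
At every $x\in\Sigma$,
\begin{equation}\label{TODA}
\sigma H=-a(V_+-V_-)+o(V+\A^2).
\end{equation}
In coordinates with $x=0$ and $\nu(x)=e_n$, we have on bounded sets
\begin{equation}\label{NOR}
\nabla_{y'}u(y)/|\nabla u(y)|=-A(x)y'+o(\sqrt V+\A).
\end{equation}
\end{prop}

\begin{proof}
Let $\ell=c\rho^{1/100}$ and $e^{-2\lambda T}=V(x)$. Let $\bar A=\bar A(\ell)\le1/\rho$ be the supremum of $|A|$ on the sheet in $B_{2\ell}$. By Lemma~\ref{TAIL}, Lemma~\ref{LIN} applies to $\psi=u-g(t)$, with $v_\pm=\pm V_\pm(x)$ and $b=W''(g)+O(|\psi|)$. We have $|\phi|\lesssim\ell^2\bar A$ and $D^2\phi(0)=(1+o(1))A(x)$, with a scalar factor.

All the bounds below are at least $\rho^{-30}$, so interpolating derivatives costs at most a factor $\ell$. We first have $\mathsf q\lesssim\ell^2\bar A$. Inserting the resulting bound for $\theta$ gives $\mathsf q\lesssim\ell^3\bar A(V+\ell^2\bar A)$. Hence, on a smaller box,
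\begin{equation}\label{TH}
|\theta|\lesssim(V+\ell^5\bar A^2)e^{\lambda|t|},\qquad|\Delta\phi|\lesssim V+\ell^5\bar A^2 .
\end{equation}

Let $\psi_e$ and $\psi_o$ be the even and odd parts of $\psi$ in $t$. Note that $\psi_o$ is also the odd part of $\theta$. Both $u=g+\psi_o+\psi_e$ and $-u(x',-t)=g+\psi_o-\psi_e$ solve \eqref{EQ}. So $(\LL+b_e)\psi_e=0$ with $b_e=W''(g)+O(|\psi_o|+\psi_e^2)$. Apply Lemma~\ref{LIN} to $\psi_e$. The function $\phi$ is unchanged, $v_\pm=(V_+-V_-)/2$, and by \eqref{TH}
\[
\mathsf q\lesssim\ell^3\bar A(V+\ell^5\bar A^2)\le\rho^{-1/2}(V+\bar A^2).
\]
This gives \eqref{TODA} with $\bar A$ in place of $\A$.

It follows that $|H|\lesssim\min\{\rho^{-1},V+\bar A^2\}\lesssim\rho^{-1/2}(\sqrt V+\bar A)$. Interior estimates for the sheet, regarded as a graph, now yield
\[
\bar A(\ell)\lesssim\A+\rho^{-1/3}\big(\sqrt V+\bar A(8\ell)\big).
\]
If $c$ is small we can iterate this fifty times, and we get $\bar A\lesssim\A+o(\sqrt V)$. This proves \eqref{TODA}.

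Finally, $\nabla_{y'}u=-g'\nabla\phi+\nabla_{y'}\theta$. By \eqref{TH} and interpolation, $\nabla\theta=o(\sqrt V+\A)$ on bounded sets. We also have $|\Delta\phi|\lesssim\ell^3/\rho$. Together with \eqref{TH}, interior estimates give
\[
|D^3\phi|\lesssim\bar A/\ell+\ell^2\big(\sup|\Delta\phi|+\rho^{-30}\big)=o(\sqrt V+\A).
\]
This proves \eqref{NOR}.
\end{proof}

For a function $\varphi\ge0$ on $\Sigma$, put
\[
I[\varphi]=|A|^2\varphi^2+\frac{\lambda a}{2\sigma}\sum_\pm V_\pm\,(\varphi+\varphi\circ\pi_\pm)^2 .
\]

\begin{prop}\label{RS}
If $\varphi:\Sigma\to[0,1]$ is Lipschitz, with compact support in the region where $\rho$ is large, then
\[
\int_\Sigma I[\varphi]\le(1+o(1))\int_\Sigma|\nabla\varphi|^2+C\int\rho^{-20}.
\]
The last integral is over the part of $\Sigma$ within distance $\rho/10$ of the support.
\end{prop}

\begin{proof}
We extend $\varphi$ to $\R^n$ as follows. Within distance $15\lambda^{-1}\log\rho$ of $\Sigma$ we use its value at the nearest point, except that we interpolate linearly across a layer of small width $\tau$ around each mid-surface $\{d_1=d_2\}$. One unit further away, the extension is zero.

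By Lemma~\ref{TAIL}, the outer transition and the gaps with $D\ge25\lambda^{-1}\log\rho$ contribute $O(\rho^{-20})$ per unit area. We ignore them, and we evaluate \eqref{SZ} for $\xi_0=|\nabla u|\varphi$.

\emph{Pairs of points attached to the same sheet.} We have $|\nabla u|=g'(d_1)+o(1)$ near the sheet, and $|\nabla u|\lesssim g'(d_1)$ farther away. Jensen's inequality along segments bounds the first term of \eqref{SZ} by $(1+o(1))\sigma\int|\nabla\varphi|^2$.

The second term is nonpositive. We keep only the pairs within distance $1/\tau$ of the sheet and at mutual distance at least $\tau$. By \eqref{NOR}, the term is at most $-\sigma\int|A|^2\varphi^2$, up to a relative error that vanishes with $\tau$, and up to $o(1)\int((V+\A^2)\varphi^2+|\nabla\varphi|^2)$.

\emph{Pairs near a mid-surface.} Let $t$ be the signed distance to the mid-surface, and let $V_*=e^{-\lambda(d_1+d_2)}$ on it. By Lemma~\ref{TAIL} and \eqref{REG}, $(1-|u|)/\sqrt{V_*}\to2\alpha\cosh\lambda t$ in $C^\infty_{loc}$. Let $\varphi_1,\varphi_2$ be the values of $\varphi$ on the two sheets. By the Poincar\'e inequality we may treat them as constants on unit balls, since the resulting errors are a small multiple of $V_*\varphi_i^2$ plus $o(1)|\nabla\varphi_i|^2$.

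We add to $\xi_0$ the function $\xi_1=\lambda\alpha\sqrt{V_*}\,(\varphi_1+\varphi_2)e^{-\lambda|t|}$, cut off at $|t|\sim1/\tau$. Pass to the limit and then let $\tau\to0$. Per unit area, the pairs on opposite sides contribute to $Q(\xi_0)$ the amount
\[
-2\alpha^2\lambda^2V_*(\varphi_1+\varphi_2)^2\int_0^\infty K_1(s)\Big(s\cosh\lambda s-\frac{\sinh\lambda s}{\lambda}\Big)\,ds .
\]
In the limit, $\xi_0+\xi_1=\lambda\alpha\sqrt{V_*}(\varphi_1e^{-\lambda t}+\varphi_2e^{\lambda t})$ is annihilated by $\LL+W''(1)$. So adding $\xi_1$ changes $Q$ by
\[
-Q(\xi_1)=-2\alpha^2\lambda^2V_*(\varphi_1+\varphi_2)^2\int_0^\infty K_1(s)\Big(\frac{\sinh\lambda s}{\lambda}-se^{-\lambda s}\Big)\,ds .
\]
The two amounts add up to $-\lambda aV_*(\varphi_1+\varphi_2)^2$, and we assign half of this to each sheet. It remains to use $Q(\xi_0+\xi_1)\ge0$ and to absorb the errors by \eqref{AVG}.
\end{proof}

Let $D=D_+$, $\pi=\pi_+$, and suppose that $D$ is not truncated. The distance $d_2$ to the next sheet satisfies $\Delta d_2\le-H\circ\pi$ and $|D^2d_2(\nu,\nu)|\lesssim|\nabla D|^2/\rho$. Hence $\Delta_\Sigma D\le-H-H\circ\pi+C|\nabla D|^2/\rho$. The terms $V_-$ in \eqref{TODA} have the favorable sign, and we obtain
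\begin{equation}\label{GAP}
\Delta_\Sigma D\le(1+o(1))\frac{2a}\sigma V_++o(1)(\A^2+\A^2\circ\pi)+C\frac{|\nabla D|^2}\rho+C\rho^{-20}.
\end{equation}
The same holds for $D_-$. We shall test such inequalities with $G(D)\Theta^2$, where $G$ is decreasing, using the identity
\begin{equation}\label{TEST}
\int|G'(D)||\nabla D|^2\Theta^2=\int G(D)\Theta^2\Delta D+2\int G(D)\Theta\,\nabla D\cdot\nabla\Theta .
\end{equation}

\begin{prop}\label{CURV}
Let $n\le7$ and let $\delta$ be small. Then $\rho\ge c\,\dist(\cdot,\B)$. If $\B=\emptyset$, then $u$ is a layer.
\end{prop}

\begin{proof}
We first show, for $n\le8$, that $V_\pm\lesssim\rho^{-1.04}$. Let $\rho=\rho(x)$, and let $\chi$ be a standard cutoff in $B_{\rho/2}(x)$. Put $h=V_+^q$ with $q=1.9$, $G=\frac{q\lambda}2h^2$, and $\varphi=h\chi^{30}$. Thus $|G'|=h'^2$, derivatives being taken in $D$. The region $D\ge\rho/200$ can be cut off at an exponentially small cost.

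Since $D\circ\pi\le D$, we have $I[\varphi]\ge|A|^2\varphi^2+\frac{2\lambda a}\sigma V_+\varphi^2$, up to a factor $1-o(1)$ and cutoff errors. So \eqref{GAP}, \eqref{TEST} and \eqref{AVG} give
\[
\int|\nabla\varphi|^2\le0.96\int I[\varphi]+C\rho^{-2}\int h^2\chi^{58}+C\rho^{n-20}.
\]
We combine this with Proposition~\ref{RS} and H\"older's inequality. The area of $\Sigma\cap B_{\rho/2}(x)$ is $O(\rho^n)$, so $\int V_+^{4.8}\chi^{60}\lesssim\rho^{n-9.6}$. If $V_+(x)\ge\rho^{-2}$, then $V_+$ is comparable to $V_+(x)$ on a disc of radius $\rho^{0.49}$. Hence $V_+(x)^{4.8}\lesssim\rho^{0.51N-8.6}$, which proves the claim. By \eqref{TODA} and interpolation, $|H|+|\nabla H|\lesssim\rho^{-1.03}$.

Suppose that the first assertion fails along a sequence $\delta_j\to0$. The usual point selection gives solutions $u_j$ and points $x_j$ with $|A(x_j)|=1/\rho_j\to0$, such that $B_{j\rho_j}(x_j)$ misses the bad set and $|A|\le2/\rho_j$ there. Rescale by $\rho_j$. The mean curvature tends to zero in $C^{0,1/50}$. So the sheets through $x_j$ converge in $C^2$ to a complete two-sided minimal hypersurface with $|A|(0)=1$. It is stable by Proposition~\ref{RS}, contrary to (B).

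If $\B=\emptyset$, then $A=0$ and $V_\pm=0$. So $\Sigma$ is a single hyperplane, and Lemma~\ref{SLI} applies.
\end{proof}

\section{Density estimates and the case of a single sheet}\label{ONE}

Fix a small $\e_0>0$. Then fix $\delta$, and afterwards $\rho_0$, so that all the terms $o(1)$ in Section~\ref{SH} are at most $\e_0$ where $\rho\ge\rho_0/2$. New constants may depend on these choices. We assume $\B\ne\emptyset$, and integrals over $\Sigma$ are taken over $\Sigma\cap\{\rho\ge\rho_0\}$.

Let $\chi_0$ be a Lipschitz function of $\rho$ that vanishes for $\rho\le\rho_0$ and equals one for $\rho\ge2\rho_0$. With $dS$ the surface measure on $\Sigma\cap\{\rho\ge\rho_0\}$, define
\[
\mu=\chi_0\,dS,\qquad \m=\big(|A|^2+\A^2+V_++V_-+\rho^{-20}\big)dS+\chi_{\{\rho\le3\rho_0\}}dx,\qquad M=\mu+\m .
\]
By \eqref{TODA}, the first variation of $\mu$ is controlled by $\m$:
\begin{equation}\label{FV}
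\Big|\int\Div_\Sigma Z\,d\mu\Big|\lesssim\int|Z|\,d\m .
\end{equation}
We write $\theta(R)=R^{-N}M(B_R(x))$. Clearly $\theta(R)\lesssim R$.

\begin{lem}\label{DEN}
The following hold for all radii larger than a constant.
\begin{itemize}
\item[(i)] $\m(B_R)\lesssim R^{-2}M(B_{2R})+R^{-10}$. Here $2$ may be replaced by any fixed number greater than $1$.
\item[(ii)] $\mu(B_R(x))\ge cR^N$ for $x\in\T$.
\item[(iii)] If $\theta(R)\lesssim1$, then $\theta(R')\lesssim1$ for $R'\le R$.
\item[(iv)] If $\theta(R)\lesssim1$, $x\in\T$, and $P$ is an affine function with $|\nabla P|\le2$, then $|P(x)|\lesssim R^{-N}\int_{B_R(x)}|P|\,d\mu+\log R$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The integral of $\gamma$ controls $|A|^2$ by Lemma~\ref{GOOD}. It controls $V_\pm$, up to $\rho^{-20}$, by the computation at the mid-surface in Proposition~\ref{RS}. It controls the volume of $\B+B_1$ by definition. Since $\rho$ is comparable to $\dist(\cdot,\B)$, that volume controls the remaining terms, up to $R^{-10}$. Where the averaging radius of $\A$ or the width of a gap is comparable to $R$, the corresponding term is also $O(R^{-20})$. Now use \eqref{GAM}, \eqref{DEC}, and the fact that $M(B_C(x))\ge c$ for $x\in\T$.

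(ii) The Michael--Simon inequality \cite{Si} and (i) give
\[
\theta(R/2)\lesssim\theta(R)^{N/(N-1)}+R^{-2}\theta(R)+R^{-N-10}.
\]
If $\theta(R)$ were very small, iterating down to a large fixed radius would contradict $M(B_C(x))\ge c$. So $\theta(R)\ge c$, while $\m(B_R)\lesssim R^{N-1}$ by (i).

(iii), (iv) Let $\psi\ge0$ be convex, and let $J(s)=s^{-N}\int\psi\,\chi(|y-x|/s)\,d\mu$, where $\chi$ is a decreasing cutoff. The monotonicity computation \cite[\S\S17--18]{Si}, with \eqref{FV}, gives
\[
J'(s)\ge-Cs^{-N}\m(B_s(x))\sup_{B_s(x)}\big(\psi+s|\nabla\psi|\big).
\]
For $\psi=1$ this reads $J'\ge-Cs^{-2}\theta(2s)$, by (i), and (iii) follows. For $\psi=|P|$ we then get $J'\ge-C(s^{-2}|P(x)|+s^{-1})$. Integrate from a large fixed radius and use (ii).
\end{proof}

\begin{lem}\label{COUNT}
Suppose that $\T\cap B_R\subset\{|x_n|\le hR\}$, with $h\ge R^{-1/4}$ small. Put $\Theta=1+\theta(R)$, and let $B'\subset\R^N$ be the ball of radius $0.99R$. Over $B'$ we have $\int|\nu'|^2d\mu\lesssim h^2\Theta R^N$.

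Moreover, there are integers $p_\pm$ with the following property. The number of points of $\Sigma\cap B_R$ above $x'$ with $\rho\ge2\rho_0$ and $\pm\nu_n\ge1/2$ differs from $p_\pm$ by $O(h\Theta R^N)$ in $L^1(B')$. Consequently, the mass $M$ over $B'$ is $(p_++p_-)|B'|+O(h\Theta R^N)$.
\end{lem}

\begin{proof}
The first estimate is \eqref{FV} with $Z=x_n\chi(x')^2e_n$, combined with Lemma~\ref{DEN}(i). The fields $\nu_n\partial_i-\nu_i\partial_n$ are tangent to $\Sigma$ and divergence free. Let $\chi_\pm(\nu_n)$ be smooth, equal to $1$ for $\pm\nu_n\ge1/2$ and to $0$ for $\pm\nu_n\le1/4$. Integrating by parts along these fields shows that the projection of $\chi_\pm|\nu_n|\mu$ onto $B'$ has total variation at most
\[
C\int_{\{|\nu'|\ge1/2\}}|A|\,d\mu+C\m(B_{0.995R})\lesssim h\Theta R^{N-1}.
\]
This projection is within $O(h^2\Theta R^N)$ in $L^1$ of the integer valued counting function. The Poincar\'e inequality concludes the proof.
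\end{proof}

The following result is of Allard type \cite{Al}. We denote by $\omega_N$ the volume of the unit ball of $\R^N$.

\begin{prop}\label{ALL}
There is $h_0>0$ such that the following holds for large $R$. If $\T\cap B_R$ lies in a slab of width $h_0R$ and $M(B_R)\le\frac32\omega_NR^N$, then $\B\cap B_{R/4}=\emptyset$.
\end{prop}

\begin{proof}
We first prove an improvement of flatness. Suppose that the hypotheses hold with $h\in[R^{-1/4},h_0]$ in place of $h_0$. We claim that they hold in $B_{\vartheta R}(y)$, for every $y\in\T\cap B_{R/2}$, with $h/2$ in place of $h$ and with a normal direction changed by $O(h)$. Here $\vartheta>0$ is a small constant.

It suffices to consider a sequence with $h\to0$. Rescale so that $R=1$ and the slab is horizontal; then $\m=o(h^2)$ in the first variation. By Lemmas~\ref{COUNT} and~\ref{DEN}(ii) we have $p_++p_-=1$, say $p_+=1$. So $\int(1-\nu_n)\,d\mu\to0$, the mass bound holds in the smaller balls, and $u$ has opposite signs on the two sides of the slab.

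Let $\phi$ be the projection of $x_n\nu_n\mu$ onto $\R^N$. It is $O(h)$ in $L^1$. Integration by parts as in Lemma~\ref{COUNT} shows that $\nabla\phi$ is the projection of $-\nu'\mu$, up to a measure of mass $o(h)$. Hence $\phi/h$ is bounded in $BV$. Next, \eqref{FV} with $Z=\chi(x')e_n$ gives $\int\nu_n\nu'\cdot\nabla\chi\,d\mu=o(h)$, while $\int(1-\nu_n)|\nu'|\,d\mu=o(h)$ by Cauchy--Schwarz. So $\phi/h$ converges in $L^1$ to a harmonic function.

Let $l$ be the tangent affine function of the limit at $y'$. The points of $\Sigma$ that are not alone on their vertical line have vanishing mass. Therefore
\[
\int_{B_{2\vartheta}(y)}|x_n-hl(x')|\,d\mu\le C\vartheta^{N+2}h+o(h).
\]
Lemma~\ref{DEN}(iv) gives $|x_n-hl|\le C\vartheta^2h+o(h)$ on $\T\cap B_\vartheta(y)$, and the claim follows.

Now suppose that the proposition fails for a sequence $R\to\infty$. Translate a bad point to the origin and take a limit $u_\infty$. Iterating the claim shows that $u_\infty$ has flatness $O(s^{-1/4})$ at every large scale $s$, around every point of its transition set. The normal directions converge at the same rate as $s\to\infty$, and their limit does not depend on the center. By Lemma~\ref{SLI}, $u_\infty$ is a layer. So $\gamma\equiv0$, although the origin is bad.
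\end{proof}

\section{An inequality for inscribed balls}\label{BALL}

In this section and the next, $n\le7$ and $0\in\B$. For large $R$ we put
\[
\zeta=(1+|x|/R)^{-10},\qquad\mathsf B=\int_{\B+B_1}\zeta^2\,dx\ge c .
\]
Since $\rho(x)\le|x|$, we have $\int_{\{\rho\le s\}}\zeta^2\,dx\lesssim s^n\mathsf B$ for $s\ge1$. If $\varphi:\Sigma\to[0,1]$ is Lipschitz and equals one on $\{\rho\le3\rho_0\}$, then
\begin{equation}\label{RSB}
\int I[\varphi]\zeta^2+c\,\mathsf B\le(1+C\e_0)\int|\nabla\varphi|^2\zeta^2+CR^{-2}\int\varphi^2\zeta^2 .
\end{equation}
To see this, repeat the proof of Proposition~\ref{RS}, extending $\varphi$ by $1$ instead of $0$ and multiplying the test function by $\zeta$. The part of $\int\gamma\zeta^2$ in $\{\rho<\rho_0\}$ is not used in that proof. It supplies $c\,\mathsf B$, with $c$ independent of $\rho_0$, and it absorbs the errors at the edge $\rho\sim\rho_0$. The error $\int\rho^{-20}\zeta^2\lesssim\rho_0^{-10}\mathsf B$ is absorbed by the choice of $\rho_0$. Constants multiplying $\e_0$, here and below, do not depend on $\delta$ or $\rho_0$.

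By \eqref{AVG}, the right side of \eqref{RSB} also controls $\int\varphi^2\zeta^2\,d\m$.

Let $r=\min\{D_+,D_-\}$ on $\Sigma$, with $r=0$ where $\rho<\rho_0$. In $B_{r(x)}(x)$ the interface is a single regular sheet. For large values of $r$ we have $r(y)\le\max\{4|x-y|,\,r(x)+|x-y|\}$. Fix a small $\beta>0$ and put $\e=\beta/100$. For large $L$ set
\[
L_-=L^{1/(1+\beta)},\qquad L_+=L^{1+\beta},\qquad b=L^{1-30\beta}.
\]
The constants in exponents $C\beta$ do not depend on $\beta$. We first regularize the interface in two ways.

\subsection*{The obstacle}
Let $\Gamma(\xi)=b^{-N}(1-|\xi|^2/4b^2)_+^{100}$, $F=\Gamma*\mu$, and $O=\{F\ge c_0\}$. For small $c_0$, Lemma~\ref{DEN}(ii) gives
\[
\T+B_{b/2}\subset O\subset\T+B_{2b}.
\]
The set $O$ is almost mean convex, however irregular $\Sigma$ may be.

\begin{lem}\label{OBS}
Suppose that an open ball of radius at least $8b$ is disjoint from $O$ and touches it at $Y$. Let $\mathbf n$ be the outer normal of the ball at $Y$. Then
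\[
\partial_{\mathbf n}F(Y)\gtrsim1/b,\qquad\operatorname{tr}_{\mathbf n^\perp}D^2F(Y)\ge-Cb^{-N-1}\m(B_{2b}(Y)).
\]
\end{lem}

\begin{proof}
Take $Y=0$ and $\mathbf n=e_n$. The set $\T$ avoids the concentric ball with radius larger by $b/2$. So $\xi_n\ge b/4$ on $\T\cap B_{2b}$, and the first estimate follows.

Write $\Gamma=G(|\xi|^2/2)$ and $Z=(\nabla'\Gamma,-\partial_n\Gamma)$. A direct computation gives
\[
\Delta'\Gamma-\Div_\Sigma Z=G''\big((\xi'\cdot\nu')^2+\xi_n^2|\nu'|^2\big)+2G'|\nu'|^2 .
\]
This is nonnegative when $\xi_n\ge b/4$, because $G''\ge49|G'|/b^2$. Integrate and use \eqref{FV}.
\end{proof}

\subsection*{The smoothed sheets}
On $\{r\ge L_-/2\}$ we have $|H|\lesssim L_-^{-2}$. Cover this set by balls of radius $cL_-$ with bounded overlap. In each ball, replace the sheet by the minimal graph with the same boundary values. Glue the signed distance functions of these graphs by a partition of unity, and let $\widetilde\Sigma$ be the zero set of the result.

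Two overlapping minimal graphs differ by a solution of a linear elliptic equation, whose $L^1$ norm is $O(L_-^2\int|H|)$. Interior estimates therefore give
\begin{equation}\label{SM}
|\nabla^i\widetilde H|\lesssim L_-^{-N-i}\m(B_{L_-}(x)),\qquad|\nabla^i\widetilde A|\lesssim L_-^{-1-i}.
\end{equation}
By the Schauder and $W^{2,2}$ estimates, $\widetilde\Sigma$ is a normal graph over $\Sigma$ with bounded height and with slope tending to zero as $L\to\infty$. Moreover $|\widetilde A-A|\lesssim L_-^{-3/2}$, and $\int|\widetilde A-A|^2\lesssim L_-^{-2}\m$ on each ball of the covering, with $\m$ evaluated on a slightly larger ball. We identify functions on $\Sigma$ and on $\widetilde\Sigma$ by the normal projection.

\begin{prop}\label{REACH}
On the part of $\widetilde\Sigma$ where $r\ge3L_-/4$ there is a locally semiconcave function $w$ with the following properties.
\begin{itemize}
\item[(a)] $c\min\{r,L_+\}\le w\le\min\{r^{1+\e},L_+/200\}$, and $w=L_+/200$ where $r\ge L_+/10$.
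\item[(b)] In the sense of distributions,
\[
\Delta w\le(1+CL^{-\beta})|\widetilde A|^2w+CL^{-\beta}\frac{|\nabla w|^2}w+L^{C\beta-N}\m(B_{L_+/10}(x)).
\]
The right side may be replaced by zero where $r\ge L_+/10$.
\end{itemize}
\end{prop}

\begin{proof}
We drop the tildes. Let $k_\pm(x)$ be the least number $k$ such that
\[
k\ge100/L_+,\qquad k\,\mathrm{Id}\ge\pm A(x),\qquad B_{1/k-3b}(x\pm\nu/k)\cap O=\emptyset .
\]
Put $k=k_++k_-$ and $w=1/k$. The balls in this definition are nested. The third condition for $k_+$ says that
\[
k_+\ge\frac{2(Y-x)\cdot\nu-6b}{|Y-x|^2-9b^2}\qquad\text{for all }Y\in O\text{ with }(Y-x)\cdot\nu>3b .
\]
Such points satisfy $|Y-x|\gtrsim\sqrt{bL_-}$. So $k_\pm$ are locally suprema of uniformly smooth functions, and hence semiconvex.

\emph{Step 1: proof of (a).} Only the bound $w\le r^{1+\e}$ is not immediate. Suppose that it fails at $x$. Then $\T$ avoids both balls of radius $r^{1+\e}-3b$. For each fixed $m$, the set $\T\cap B_{mr}(x)$ therefore lies in a slab with $h\le C_mr^{-\e}$.

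There is only one sheet in $B_r(x)$. So Lemma~\ref{COUNT} gives $\theta(mr)\le C+C_mr^{-\e}\theta(2mr)$. We start from the trivial bound $\theta\le C_mr$ and iterate a fixed number of times, which shows that $\theta(mr)$ is bounded. One more application gives $\theta(mr)\to\omega_N$ as $L\to\infty$.

By Propositions~\ref{ALL} and~\ref{CURV}, $\rho(x)\ge cmr$. For large $m$, the number $r$ is then the distance to another, almost parallel, sheet. Its nearest point lies in one of the two balls, a contradiction.

\emph{Step 2: the inequality for $k_+$.} Let $k_+$ be twice differentiable at $x$. We claim that, for every tangent vector $v$,
\begin{equation}\label{KEY}
\Delta k_++|A|^2k_+\ge4v\cdot\nabla k_+-2v\cdot(k_+-A)v-\mathcal E,
\end{equation}
where
\[
\mathcal E=CL^{-\beta}k_+(|A|^2+|v|^2)+L^{C\beta-N-2}\m(B_{L_+/10}(x)).
\]
This is clear if $k_+(x)=100/L_+$. There are two other cases.

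\emph{Case 1: $k_+(x)$ is an eigenvalue of $A$, with unit eigenvector $e_1$.} Extend $e_1$ to a unit field $e$ with $\nabla_1e=v-v_1e_1$ and $\nabla_ie=0$ for $i>1$ at $x$. The function $A(e,e)$ touches $k_+$ from below. By the Simons and Codazzi identities,
\[
\Delta k_++|A|^2k_+\ge4\sum_{i>1}v_i\nabla_ik_+-2v\cdot(k_+-A)v-C\big(|\nabla^2H|+|H||A|^2\big).
\]
It remains to bound $\nabla_1k_+=\nabla_1A_{11}$. The sheet lies in $O$, so it enters the tangent ball of radius $1/k_+$ by at most $3b$. A Taylor expansion along $\pm se_1$ gives $|\nabla_1A_{11}|\lesssim bs^{-3}+sL_-^{-3}$. Choosing $s^4=bL_-^3$, we get $|\nabla_1A_{11}|\lesssim L^{-\beta}L_+^{-2}\le L^{-\beta}k_+|A|$. With \eqref{SM}, this proves \eqref{KEY}.

\emph{Case 2: the ball touches $O$ at a point $Y$.} Let $\psi$ be smooth and touch $1/k_+$ from below at $x$, with Hessian arbitrarily close to that of $1/k_+$. Put $z=x+\psi\nu$ and $\varrho=\psi-3b$. Write $Y=z+\varrho\mathbf n$ and $\mathsf c=1+\mathbf n\cdot\nu$, so that $|Y-x|^2=9b^2+2\psi\varrho\,\mathsf c$.

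Within $2b$ of $Y$ there is a point of $\T$, and it lies at depth at least $b$ in $B_\psi(z)$. Since $A(x)\le k_+$, the sheet enters that ball by $O(s^3/L_-^2)$ at distance $s$ from $x$. Hence $|Y-x|^3\gtrsim bL_-^2$, and
\begin{equation}\label{C}
\mathsf c\gtrsim b^{2/3}L_-^{4/3}L_+^{-2}.
\end{equation}

Extend $\mathbf n$ to a unit field near $x$, and regard $Y=z+\varrho\mathbf n$ as a map on the sheet. Then $F(Y)\le c_0$, with equality at $x$. We have $Dz=(1-\psi A)+\nu\otimes\nabla\psi$, so the first order condition is
\[
\mathbf n\cdot Dz+\nabla\psi=0,\qquad\text{that is,}\qquad\nabla\psi=(1-\psi A)p,\quad p:=-\mathbf n^{\top}/\mathsf c ,
\]
where $\mathbf n^\top$ is the tangential part of $\mathbf n$.

Let $S$ be the reflection that sends $\nu$ to $-\mathbf n$. It is given on tangent vectors by $S\xi=\xi-(\xi\cdot\mathbf n)(\mathbf n+\nu)/\mathsf c$. Since $(\mathbf n+\nu)\cdot Dz=0$, the component of $Dz$ in $\mathbf n^\perp$ is $S(1-\psi A)$. Choose $D\mathbf n=(\psi/\varrho)SA$ at $x$. Then $DY=S$ is an isometry onto $\mathbf n^\perp$, and
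\[
0\ge\Delta(F\circ Y)=\operatorname{tr}_{\mathbf n^\perp}D^2F+\partial_{\mathbf n}F\;\mathbf n\cdot\Delta Y .
\]
By Lemma~\ref{OBS}, $\mathbf n\cdot\Delta Y\le Cb^{-N}\m(B_{2b}(Y))$. On the other hand,
\[
\mathbf n\cdot\Delta Y=\mathbf n\cdot\Delta z+\Delta\psi-\frac{\psi^2}\varrho|A|^2,\qquad
\Delta z=(H+\Delta\psi-\psi|A|^2)\nu-2A\nabla\psi-\psi\nabla H .
\]
Divide by $\mathsf c$ and use \eqref{SM} and \eqref{C}. Since $b/(\varrho\,\mathsf c)\lesssim L^{-\beta}$, we find
\[
\Delta\psi\le(1+CL^{-\beta})\psi|A|^2-2A\nabla\psi\cdot p+L^{C\beta-N}\m(B_{L_+/10}(x)).
\]
With $\tau=-k_+p$, this becomes
\[
\nabla k_+=(k_+-A)\tau,\qquad\Delta k_++|A|^2k_+\ge2\tau\cdot(k_+-A)\tau-\mathcal E .
\]
Since $(\tau-v)\cdot(k_+-A)(\tau-v)\ge0$, we obtain \eqref{KEY}.

\emph{Step 3: adding the two sides.} The function $k_-$ satisfies \eqref{KEY} with $-A$ in place of $A$. When we add the two inequalities for the same $v$, the terms $v\cdot Av$ cancel. Taking $v=\nabla k/k$, we get
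\[
\Delta k+(1+CL^{-\beta})|A|^2k\ge(2-CL^{-\beta})\frac{|\nabla k|^2}k-L^{C\beta-N-2}\m(B_{L_+/10}(x)).
\]
This is (b) almost everywhere. The singular part of $\Delta w$ is nonpositive by semiconcavity.
\end{proof}

Fix a large $L_0$, and let $L_{j+1}=L_j^{1+\beta}$.

\begin{prop}\label{AMP}
Let $J$ be large, and let $\eta:\Sigma\to[0,1]$ be Lipschitz and equal to one on $\{r\le L_J\}$. Put $\mathsf e=R^{-2}\int\eta^2\zeta^2$. For $R$ large depending on $J$,
\[
\mathsf B\le CL_J^{-4.6}\int|\nabla\eta|^2\zeta^2+C\mathsf e,
\]
with $C$ independent of $J$, $R$ and $\eta$.
\end{prop}

\begin{proof}
For $j<J$, let $\mathcal C_j$ be the class of Lipschitz functions $\chi:\Sigma\to[0,1]$ that equal $1$ on $\{r\le L_j\}$ and $0$ on $\{r\ge L_j^{1+2\e}\}$. Let $\mathcal C_J=\{\eta\}$. All these functions are at most $\eta$. Set
\[
a_j=\inf_{\chi\in\mathcal C_j}\int|\nabla\chi|^2\zeta^2 .
\]

Fix $1\le j<J$, $\chi\in\mathcal C_{j-1}$ and $\chi^+\in\mathcal C_{j+1}$. Let $w$ be given by Proposition~\ref{REACH} with $L=L_j$. Put $q=7/3$, $\ell=L^{1+\e}$, $\bar w=w/\ell$, and
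\[
\varphi=\min\{1,\bar w^{-q}\},\qquad
G=\frac1\ell\Big[\frac{q^2}{2q+1}\max\{\bar w,1\}^{-2q-1}+\frac{(1-\sqrt{\bar w})_+}{100}\Big].
\]
By (a), $\varphi=1$ where $r\le L$, and we extend it by $1$ to the rest of $\Sigma$. Since $q^2/(2q+1)=49/51$, we have, with derivatives taken in $w$,
\[
|G'|\ge\varphi'^2,\qquad wG\le0.975\,\varphi^2,\qquad \frac{G^2}{|G'|}\lesssim\min\{1,\sqrt{\bar w}\}\,\varphi^2 .
\]
Also $L^{-\beta}G/w=o(|G'|)$ as $L\to\infty$, because $\bar w\gtrsim L^{-\beta-\e}$.

Use \eqref{TEST} on $\widetilde\Sigma$, with $w$ in place of $D$ and $\Theta=(1-\chi)\chi^+\zeta$. On the support of $\chi$ we have $\bar w\le L^{-\beta/3}$. On the support of $\nabla\chi^+$ we have $\varphi\lesssim(\ell/L_+)^q$.

The region $\{r\ge L_-\}$ has area at most $L^{N+C\beta}$ in any ball of radius $L_+$. So the last term in (b) contributes at most $L^{C\beta-1}\int\zeta^2d\m$, over a set on which $\chi^+=1$ and $\varphi\ge L^{-C\beta}$. The same bound holds for the error made in replacing $\widetilde A$ by $A$. If $\beta$ is small, Young's inequality gives, for $\Phi=\varphi\chi^+$,
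\begin{multline*}
\int|\nabla\Phi|^2\zeta^2\le0.98\int|A|^2\Phi^2\zeta^2+L^{-1/2}\int\Phi^2\zeta^2\,d\m\\
+C(\ell/L_+)^{2q}\int|\nabla\chi^+|^2\zeta^2+CL^{-\beta/6}\int|\nabla\chi|^2\zeta^2+C\mathsf e .
\end{multline*}
The first two terms on the right are absorbed by \eqref{RSB}. By (a), the function $(2\Phi-1)_+$ belongs to $\mathcal C_j$. Since $2q(1-\e/\beta)=4.62$, we conclude that, for $L_0$ large,
\[
a_j\le\theta_ja_{j+1}+\tfrac18a_{j-1}+C\mathsf e,\qquad\theta_j:=\tfrac14(L_j/L_{j+1})^{4.6}.
\]
By induction, $a_j\le2\theta_ja_{j+1}+4^{-j}a_0+C\mathsf e$.

To bound $a_0$, take a cutoff that is a function of $r$. On its transition region, $\m$ dominates $dS$ up to a constant depending on $L_0$. By \eqref{RSB}, $a_0\le C(L_0)(a_j+\mathsf e)$ for every $j\ge1$. Hence there is a fixed $j_1$ such that
\[
a_j\le(L_j/L_{j+1})^{4.6}a_{j+1}+C\mathsf e\qquad\text{for }j_1\le j<J .
\]
Finally, $\mathsf B\lesssim a_{j_1}+\mathsf e$ by \eqref{RSB}.
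\end{proof}

\section{Proof of Theorem \ref{STAB}}\label{PF}

We now construct a cutoff whose energy is too small for Proposition~\ref{AMP}.

\begin{lem}\label{CUT}
Let $L$ be large and $\rho_1=L^{1.001}$. There is a Lipschitz function $\eta:\Sigma\to[0,1]$, equal to one on $\{r\le L\}$, such that $\eta^2\le C_L(V_+^{7/2}+V_-^{7/2})$ on $\{\rho\ge2\rho_1\}$. With $\mathsf e=R^{-2}\int\eta^2\zeta^2$ and $R$ large, it satisfies
\[
\int|\nabla\eta|^2\zeta^2\le CL^{4.51}\mathsf B+C_L\mathsf e,\qquad\int\big(V_+^{9/2}+V_-^{9/2}\big)\zeta^2\le C_L(\mathsf B+\mathsf e).
\]
\end{lem}

\begin{proof}
Let $h=1$ on $[0,L]$. Let $-h'/h=1/L$ on $(L,L^2)$ and $-h'/h=7\lambda/4$ on $(L^2,\infty)$. Put
\[
G(s)=\int_s^\infty h'^2+L^{-1}\big(1-\sqrt{s/L}\big)_+ .
\]
Then $|G'|\ge h'^2$ and $G\le\frac{7\lambda}8h^2$. Let $\chi$ be a cutoff in $\rho$ that vanishes for $\rho\le\rho_1$ and equals one for $\rho\ge2\rho_1$. We take
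\[
\eta=1-\chi\,(1-h(D_+))(1-h(D_-)).
\]

Let $D=D_+$ and $\varphi=1-\chi(1-h(D))$, so that $h(D)\le\varphi\le\eta$. Since $D\circ\pi\le D$,
\[
I[\varphi]\ge|A|^2\varphi^2+\frac{2\lambda a}\sigma V_+h(D)^2 .
\]
We use \eqref{GAP} and \eqref{TEST} with $\Theta=\chi\zeta$.

On the support of $\chi$, we have $h(D)\le\exp(-c\rho^{1/1001})$ in the two regions $\{D\ge\rho/200\}$ and $\{D\ge L^2/2,\ \rho\le L^3\}$. These regions contribute $O(\mathsf B)$, and so does a cutoff that removes the first of them. Elsewhere $G/\rho=o(|G'|)$ as $L\to\infty$, so the gradient term in \eqref{GAP} is absorbed. On the support of $\nabla\chi$, outside the two regions, we have $G^2/|G'|\lesssim\sqrt{D/L}$.

The terms $\A^2$ and $\A^2\circ\pi$ are handled by \eqref{AVG}, using $h(D)\le\varphi\circ\pi$ for the second. We arrive at
\[
\int|\nabla\varphi|^2\zeta^2\le0.9\int I[\varphi]\zeta^2+C\int\sqrt{D/L}\,|\nabla\chi|^2\zeta^2+C\mathsf B+C_L\mathsf e .
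\]
Normal segments of length $cD$ are disjoint. Hence $\int_{\{\rho\le2\rho_1\}}(1+D)\zeta^2\,dS\lesssim\rho_1^n\mathsf B$, and
\[
\int\sqrt{D/L}\,|\nabla\chi|^2\zeta^2\lesssim\rho_1^{n-2}L^{-1/2}\,\mathsf B\le L^{4.51}\,\mathsf B .
\]
Here we used $n\le7$. By \eqref{RSB}, both $\int|\nabla\varphi|^2\zeta^2$ and $\int I[\varphi]\zeta^2$ are at most $CL^{4.51}\mathsf B+C_L\mathsf e$. The same argument applies to $D_-$. Since $h(D_\pm)^2$ is comparable to $V_\pm^{7/2}$, with constants depending on $L$, the lemma follows.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{STAB}]
By Proposition~\ref{CURV}, it is enough to rule out $0\in\B$. Apply Proposition~\ref{AMP} and Lemma~\ref{CUT} with $L=L_J$. This gives
\[
\mathsf B\le CL^{-0.09}\,\mathsf B+C_L\mathsf e .
\]
We fix $J$ large, so that $c\le\mathsf B\le C_L\mathsf e$ for all large $R$. On the other hand, $\int\zeta^2dS\lesssim R^7$. By Lemma~\ref{CUT} and H\"older's inequality,
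\[
\mathsf e\le C_LR^{-2}\mathsf B+C_LR^{-2}(\mathsf B+\mathsf e)^{7/9}R^{14/9}\le C_LR^{-2}\mathsf e+C_LR^{-4/9}\mathsf e^{7/9}.
\]
Thus $\mathsf e\to0$ as $R\to\infty$, a contradiction.
\end{proof}

\section{Monotone solutions and extension to dimension eight}\label{EXT}

Theorem~\ref{MONO} is contained in Theorem~\ref{STAB} when $n\le7$, so let $n=8$. The limits $u^\pm$ of $u$ as $x_8\to\pm\infty$ are stable solutions in $\R^7$. Their kernel is $\int K\,dz_8$, which again satisfies (K) and has the same integral in case \eqref{K1}. By Theorem~\ref{STAB}, each of them is a layer or a constant $\pm1$.

We deduce, as in \cite{AAC}, that $u$ minimizes the energy
\[
\mathcal J(v)=\frac14\iint(v(x)-v(y))^2K(x-y)\,dx\,dy+\int W(v)
\]
under compactly supported perturbations. The argument is the calibration of \cite{CEF}. Let $v$ be a smooth competitor with values in $[-1,1]$, and let $u_s=u(\cdot+se_8)$. Where $u_s>v$ we have $\LL\max\{v,u_s\}\le\LL u_s$. Hence $\mathcal J(\max\{v,u_s\})$ is nonincreasing for $s\le0$. Likewise, $\mathcal J(\min\{v,u_s\})$ is nondecreasing for $s\ge0$. With $\bar v=\max\{v,u\}$, this gives
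\[
\mathcal J(\bar v)\le\mathcal J(\max\{v,u^-\}),\qquad\mathcal J(u)\le\mathcal J(\min\{\bar v,u^+\}).
\]
Applied to a layer, whose limits are $\pm1$, these inequalities show that layers are minimizers. So $u^\pm$ are minimizers. The inequality $\mathcal J(\max)+\mathcal J(\min)\le\mathcal J(v_1)+\mathcal J(v_2)$ for two functions $v_1,v_2$ then yields $\mathcal J(u)\le\mathcal J(\bar v)\le\mathcal J(v)$.

The next lemma uses only Section~\ref{PRE}.

\begin{lem}\label{MIN}
Let $u_j$ be minimizers in $\R^8$ with $\partial_8u_j\ge0$, and let $R_j\to\infty$. Along a subsequence, the area measures of $R_j^{-1}(\Sigma_j\setminus\B_j)$ converge to zero or to the area measure of a hyperplane.
\end{lem}

\begin{proof}
We follow the argument of Modica \cite{Mo}. Comparison with a constant bounds the energy in $B_R$ by $CR^N$. By \eqref{DEC} and \eqref{GAM}, for each fixed $\delta$ the bad set in $B_R$ is covered by $O(R^{N-2})$ unit balls.

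Let $\sigma_0$ be the energy of a layer per unit area. By Lemma~\ref{GOOD}, the energy is at least $\sigma_0-o(1)$ times the area of $\Sigma_j\setminus\B_j$, where $o(1)\to0$ with $\delta$. Changing $\delta$ alters this area only by $O(R^{N-2})$. Therefore $u_j(R_j\cdot)\to\chi_E-\chi_{E^c}$ in $L^1_{loc}$ for some set $E$. The limit area measure is at least the perimeter of $E$, and at most $\sigma_0^{-1}$ times the limit energy measure.

Conversely, let $E'$ be a compact perturbation of $E$, approximated by smooth sets. The profile $g$, composed with the signed distance to $R_j\partial E'$, has energy $(\sigma_0\operatorname{Per}E'+o(1))R_j^N$ in the dilated ball. We join it to $u_j$ across a shell of thickness $O(R_0)$. Averaging over the shells in a thin annulus, we can make the cost $o(R_j^N)$.

So $E$ minimizes the perimeter, and the area measures converge to its perimeter. The set $E$ is also monotone in $x_8$. By the solution of the Bernstein problem in $\R^8$ (see \cite{Gi}, and its use in \cite{S}), $E$ is trivial or a half-space.
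\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{MONO}]
In Sections~\ref{SH} and~\ref{ONE}, the restriction $n\le7$ was used only to invoke (B) in Proposition~\ref{CURV}. For monotone minimizers in $\R^8$, the limit hypersurface in that proof lies in a hyperplane by Lemma~\ref{MIN}. So both sections apply to $u$.

Suppose that $\B\ne\emptyset$. By Lemmas~\ref{MIN} and~\ref{DEN}, along a sequence $R\to\infty$ the set $\T\cap B_R$ lies in a slab of width $o(R)$, and $M(B_R)\le(1+o(1))\omega_NR^N$. Proposition~\ref{ALL} shows that $\B\cap B_{R/4}=\emptyset$, a contradiction. Hence $\B=\emptyset$, and $u$ is a layer by Proposition~\ref{CURV}.
\end{proof}

\end{document}
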